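\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\dE}{\mathbb{E}}
\newcommand{\dP}{\mathbb{P}}
\newcommand{\dR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\IND}{\mathbf{1}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\sz}{\operatorname{size}}
\newcommand{\veps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Quantum percolation on hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider bond percolation with parameter $p$ on the tiling of the hyperbolic plane by regular $m$-gons, $m\geq 4$, with $q$ of them at each vertex. We prove that every infinite cluster has absolutely continuous spectrum once $pq$ exceeds a constant depending only on $m$. The order $1/q$ of this threshold is optimal, and the absolutely continuous part carries nearly all the spectral mass when $pq$ is large. To our knowledge, these are the first one-ended graphs on which quantum percolation is shown to occur for some $p<1$. The result follows from a criterion for Cayley graphs which fibre over a tree. This criterion also applies to even Coxeter groups and to the product of a tree with a lattice.
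\end{abstract}

\section{Introduction}

This paper is about the spectrum of percolation clusters on graphs with cycles. We give a criterion for the presence of absolutely continuous spectrum whose only small parameter is the inverse of the mean degree.

\paragraph{Hyperbolic lattices.} For integers with $1/m+1/q<1/2$, let $X_{m,q}$ be the graph of vertices and edges of the tiling of the hyperbolic plane by regular $m$-gons, $q$ of which meet at each vertex. It is transitive and $q$-regular. Unlike a tree, it has one end: the complement of a finite set has exactly one infinite component.

In bond percolation, each edge is kept, or \emph{open}, independently with probability $p$. The components of the open subgraph are the \emph{clusters}. On $X_{m,q}$ they are all finite if $p\leq 1/(q-1)$. Benjamini and Schramm \cite{BS} showed that, as $p$ increases, there is first a phase with infinitely many infinite clusters and then a phase with a single one.

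\paragraph{Adjacency operator.} Consider percolation on a transitive graph with root $e$, and let $A$ be the adjacency operator of the open subgraph. It is bounded and self-adjoint, and it is the direct sum of its restrictions to the clusters. Let $\mu_e$ be its spectral measure at the vector $\delta_e$, and let $\mu_e^{\ac}$ be the absolutely continuous part of $\mu_e$. If $p<1$, finite clusters produce atoms, so $\mu_e$ cannot be absolutely continuous almost surely. For $0<\veps<1$, we say that the percolation is \emph{$\veps$-extended} if
$$
\dE\,\mu_e^{\ac}(\dR)\geq 1-\veps
$$
and, with probability one, the restriction of $A$ to each infinite cluster has non-trivial absolutely continuous spectrum.

\paragraph{Quantum percolation.} Whether $\mu_e^{\ac}$ can be non-zero for $p<1$ is the quantum percolation problem, which goes back to de Gennes, Lafore and Millot \cite{GLM}. Positive answers are known on trees. Bordenave \cite{Bor} treated a regular tree with $p$ close to $1$, and Arras and Bordenave \cite{AB} treated every $p$ for which the mean degree is large. See Becker and Oltman \cite{BO2} for recent work on regular trees. On $\mathbb Z^2$, Bordenave, Sen and Vir\'ag \cite{BSV} proved that $\dE\mu_e$ has a continuous part in the supercritical phase. This does not exclude that $\mu_e$ is purely atomic.

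More is known for the Anderson model, in which a random potential is added to the adjacency operator of the whole graph. Absolutely continuous spectrum at weak disorder was obtained on regular trees by Klein \cite{Klein}, and on the product of a tree with a finite graph in \cite{FHH,KS}. Recent preprints obtain it on a hyperbolic square lattice \cite{BO1} and, for uniformly distributed potentials, on $\mathbb Z^n$ with $n\geq3$ \cite{OA}. These results do not cover percolation, where the disorder is discrete and disconnects the graph. We know of no one-ended graph for which the problem has been settled.

\begin{theorem}\label{th:tiling}
For every $m\geq4$ and $0<\veps<1$, there exists $d_0=d_0(m,\veps)$ such that percolation on $X_{m,q}$ is $\veps$-extended for all $q$ and $p\in(0,1]$ with $pq\geq d_0$.
\end{theorem}

The quantum and classical thresholds of $X_{m,q}$ thus differ by at most a factor depending on $m$, when $q$ is large. The theorem covers values of $p$ for which almost all edges are deleted. It also covers $p$ close to $1$, where the infinite cluster is unique.

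\paragraph{Coxeter groups.} A Coxeter group has a presentation $\langle s_1,\ldots,s_q\mid s_i^2,\ (s_is_j)^{n_{ij}}\rangle$, with $n_{ij}=n_{ji}\in\{2,3,\ldots,\infty\}$ for $i\neq j$. It is \emph{even} if all finite $n_{ij}$ are even. Call $s_i$ and $s_j$ \emph{linked} if $n_{ij}<\infty$. For these groups we can also locate the absolutely continuous spectrum.

\begin{theorem}\label{th:coxeter}
Consider the Cayley graph of an even Coxeter group with $q$ generators, each linked to at most $\Delta$ others. For every $0<\veps<1$ and $0<E<2$, there exists $d_0=d_0(\Delta,\veps,E)$ such that the following holds if $pq\geq d_0$. The percolation is $\veps$-extended and, with probability one, the absolutely continuous spectrum of each infinite cluster contains $[-E\sqrt{pq},E\sqrt{pq}]$.
\end{theorem}

The case $\Delta=2$ contains the lattices $X_{4n,q}$, uniformly in $n$. Among them are the standard Cayley graphs $X_{4n,4n}$ of the surface groups. The case $\Delta=0$ is the regular tree, for which we recover the mass estimate of \cite[Theorem 1]{AB}.

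\paragraph{Products and large groups.} If $p$ stays away from $1$, much less structure is needed. Recall that a group is \emph{large} if one of its finite index subgroups maps onto the free group of rank two.

\begin{theorem}\label{th:product}
Let $0<\veps<1$.
\begin{enumerate}[(i)]
\item For $M\geq1$ and $0<\kappa_0<1$, there exists $d_0=d_0(M,\kappa_0,\veps)$ with the following property. On the Cartesian product of the $k$-regular tree with any Cayley graph of degree at most $Mk$, percolation is $\veps$-extended whenever $d_0/k\leq p\leq1-\kappa_0$.
\item Every finitely generated large group has a finite index subgroup with a Cayley graph on which percolation with $p=1/2$ is $\veps$-extended.
\end{enumerate}
\end{theorem}

Statement (i) applies to the product of a tree with $\mathbb Z^n$ studied by Grimmett and Newman \cite{GN}. Statement (ii) applies to the fundamental groups of closed hyperbolic $3$-manifolds, which are large by Agol's theorem \cite{Agol}.

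\section{Main results}\label{sec:main}

\paragraph{Model definition.} Let $\Gamma$ be a group with identity $e$, generated by two disjoint finite symmetric sets $\cA$ and $\cB$ which do not contain $e$. Its Cayley graph has edges $\{g,gs\}$ with $s\in\cA\cup\cB$. Set $F=\langle\cA\rangle$ and $k=|\cA|$. We say that the graph \emph{fibres over a tree of degree $k$} if
\begin{itemize}
\item the Cayley graph of $(F,\cA)$ is a tree, and
\item there is a homomorphism $\varphi:\Gamma\to F$ with $\varphi(a)=a$ for $a\in\cA$ and $\varphi(b)=e$ for $b\in\cB$.
\end{itemize}
Let $\Lambda=\ker\varphi$. Every vertex is uniquely of the form $\lambda v$ with $\lambda\in\Lambda$ and $v\in F$. We identify each \emph{fibre} $\Lambda v$ with $\Lambda$ through the coordinate $\lambda$. An edge labelled $a\in\cA$ joins the fibres over $v$ and $va$ and preserves $\lambda$. An edge labelled $b\in\cB$ stays in the fibre over $v$ and joins $\lambda$ to $\lambda vbv^{-1}$.

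Let $T_a\subset F$ be the set of reduced words starting with $a$. We call $\varphi^{-1}(T_a)$ the \emph{branch} $a$, and we set
$$
\Lambda_a=\langle vbv^{-1}:\ v\in T_a,\ b\in\cB\rangle\subset\Lambda .
$$
The fibration is \emph{free} if $\cA$ is the union of two sets, in each of which the subgroups $\Lambda_a$ generate their free product. Finally, for percolation with parameter $p$ and $\Im z>0$, we put
$$
d=pk,\qquad H=\frac{A}{\sqrt d},\qquad g(z)=\langle\delta_e,(H-z)^{-1}\delta_e\rangle,\qquad \bar g(z)=\dE g(z).
$$

\paragraph{The criterion.} Our main estimate bounds the resolvent arbitrarily close to the real axis in terms of its average at a fixed distance $\eta_0$ from the axis.

\begin{theorem}\label{th:main}
Let $\veps,\kappa_0\in(0,1]$, and set $L=2/(\kappa_0\veps)$ and $\eta_0=\kappa_0^2\veps^3/10$. There exists $d_0=d_0(\veps,\kappa_0)$ with the following property. Assume that the Cayley graph fibres over a tree, that $d\geq d_0$, and that either $p\leq1-\kappa_0$ or the fibration is free. Then, for all $E\in\dR$ and $0<\eta\leq\eta_0$,
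$$
\dE\min\big(\Im g(E+i\eta),L\big)\geq\Im\bar g(E+i\eta_0)-3\veps .
$$
\end{theorem}

\begin{corollary}\label{cor:main}
Assume that the Cayley graph fibres over a tree, and that either $p\leq1-\kappa_0$ or the fibration is free.
\begin{enumerate}[(i)]
\item Let $\eta_0$ and $d_0$ be as in Theorem \ref{th:main}, and let $d\geq d_0$. With probability one, the absolutely continuous spectrum of $H$ on each infinite cluster contains the open set $I=\{E:\Im\bar g(E+i\eta_0)>3\veps\}$.
\item If $|\cB|\leq Mk$, $0<\veps<1$ and $d$ is larger than a constant depending only on $(M,\kappa_0,\veps)$, the percolation is $\veps$-extended.
\end{enumerate}
\end{corollary}

\paragraph{Resolvent recursive equation.} The group $\Gamma$ acts on the left on percolation configurations $\omega$ and preserves their law. Let $\cM$ be the set of essentially bounded random operators $x$ on $\ell^2(\Lambda)$ whose matrix entries satisfy $x_{\gamma\omega}(\gamma\lambda,\gamma\lambda')=x_\omega(\lambda,\lambda')$ for all $\gamma\in\Lambda$. This is a von Neumann algebra, with faithful normal tracial state
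$$
\tau(x)=\dE\,x(e,e),
$$
see for example \cite[Section 5]{AL}. The entrywise expectation $\dE x$ is a deterministic element of $\cM$. For $a\in\cA$, the formula
$$
(\alpha_ax)_\omega(a\lambda a^{-1},a\lambda'a^{-1})=x_{a^{-1}\omega}(\lambda,\lambda')
$$
defines a $*$-automorphism $\alpha_a$ of $\cM$ which preserves $\tau$ and commutes with $\dE$.

Fix $z=E+i\eta$ with $\eta>0$. We use the following elements of $\cM$.
\begin{itemize}
\item $B$ is the restriction of $H$ to the fibre over $e$.
\item $P_a$ is the diagonal projection onto those $\lambda$ for which the edge $\{\lambda,\lambda a\}$ is open.
\item $G$ is the compression of $(H-z)^{-1}$ to the fibre over $e$, so that $G(e,e)=g(z)$.
\item $G^a$ is defined like $G$, after deleting the branch $a$.
\item $G_a$ is the resolvent of the restriction of $H$ to the branch $a$, compressed to the fibre over $a$.
\end{itemize}
The last three have norm at most $1/\eta$ and non-negative imaginary part $\Im x=(x-x^*)/2i$. Left translation by $a$ maps $F\setminus T_{a^{-1}}$ onto $T_a$. Hence
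\begin{equation}\label{eq:stat}
G_a=\alpha_a(G^{a^{-1}}),\qquad P_a=\alpha_a(P_{a^{-1}}).
\end{equation}
The Schur complement formula gives
\begin{equation}\label{eq:rec}
G=(B-z-S)^{-1},\qquad G^a=(B-z-S^a)^{-1},
\end{equation}
where
$$
S=\frac1d\sum_{a\in\cA}P_aG_aP_a,\qquad S^a=S-\frac1dP_aG_aP_a .
$$

Let $\cM_a$ be the von Neumann subalgebra of those $x\in\cM$ which depend only on the edges inside the branch $a$ and satisfy $x(\lambda,\lambda')=0$ unless $\lambda^{-1}\lambda'\in\Lambda_a$. A path inside the branch keeps its coordinate in one coset $\lambda\Lambda_a$, so $G_a\in\cM_a$. The configurations in the $k$ branches and the $k$ projections $P_a$ are mutually independent.

\paragraph{Discussion.} We take our strategy from \cite{AB}, which deals with the case where $\Lambda$ is trivial. An average over many independent branches brings the recursion close to a deterministic fixed point equation, uniformly in the degree. The inversion then rotates the deviation from the fixed point, and this lack of alignment forces the deviation to be small.

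In \cite{AB}, following Froese, Hasler and Spitzer \cite{FHS}, deviations are measured by moments of the convex function $h\mapsto|h-h_0|^2/(\Im h\Im h_0)$, after the finite pendant subtrees have been removed. In our setting the fibre may be infinite. It then meets traps almost surely, and these need not be attached through a single edge. We therefore measure deviations by a bounded quantity, which treats an operator of small von Neumann rank as small whatever its norm. The main work is to show that the resonances of the $k$ branches remain small after they have been summed, even if $k$ is much larger than $d$. This is Proposition \ref{prop:trunc}. Convexity enters there through the inequality \eqref{eq:parallel}, and non-alignment is Lemma \ref{le:align}.

Several other ingredients are borrowed. Matrix-valued recursions with a finite fibre appear in \cite{FHH,KS}, and von Neumann dimension was applied to percolation in \cite{BSV}. The norm bound in Lemma \ref{le:average} is the usual inequality for sums of free variables \cite{Voi}. Lemma \ref{le:contract} is a form of a theorem of Helton, Rashid Far and Speicher \cite{HRS}. The computation in Lemma \ref{le:align} is classical for free convolution with a semicircle law \cite{Biane}. Lowering $\eta$ by a continuity argument is standard in random matrix theory. For a short proof on the Bethe lattice by a stability argument, see \cite{JL}.

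The method does not reach triangulations, lattices of small degree or $\mathbb Z^n$. It also leaves open whether a small singular continuous part is present.

\paragraph{Organization of the rest of the paper.} Section \ref{sec:proof} derives Theorem \ref{th:main} from Proposition \ref{prop:trunc}, which is proved in Section \ref{sec:res}. Section \ref{sec:spec} contains the proof of Corollary \ref{cor:main} and constructs the fibrations needed for Theorems \ref{th:tiling}, \ref{th:coxeter} and \ref{th:product}.

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

In this section and the next, $\veps$ and $\kappa_0$ are fixed and $0<\eta\leq\eta_0$. We set
$$
\kappa=1\ \text{ if the fibration is free},\qquad \kappa=1-p\ \text{ otherwise},
$$
so that $\kappa_0\leq\kappa\leq1$. The symbols $O(\cdot)$ and $o(\cdot)$ refer to the limit $d\to\infty$. They may depend on $(\veps,\kappa_0)$, but are uniform in the graph, in $p$, in $z$ and in $a\in\cA$. We always take $d$ large enough, and we often use that $k\geq d$.

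\subsection{Small operators}

For $x\in\cM$, let $\|x\|$ be the essential supremum of the operator norm, and let $\|x\|_j=\tau(|x|^j)^{1/j}$. The rank $\rk x$ is the trace of the projection onto the closed range of $x$. It is subadditive, and it satisfies $\rk x^*=\rk x$ and $\rk(x_1xx_2)\leq\rk x$. We use H\"older's inequality for the norms $\|\cdot\|_j$. We also use the min-max inequality: for self-adjoint $x,x',r$ and real $s,\beta$,
\begin{equation}\label{eq:minmax}
x\leq x'+\beta+r\quad\Longrightarrow\quad\tau(\IND_{x>s+\beta})\leq\tau(\IND_{x'>s})+\rk r .
\end{equation}
It holds because the ranges of $\IND_{x>s+\beta}$ and $\IND_{x'\leq s}$ and the kernel of $r$ have trivial intersection. We refer to \cite{FK} for these facts.

Define
$$
\sz(x)=\inf\{\|u\|_1+\rk r:\ x=u+r\}.
$$
This function is subadditive and invariant under $\alpha_a$, and it is at most $\|x\|_2$ and at most $\rk x$. We write $x\approx x'$ if $x-x'=u+r$ with $\|u\|=o(1)$ and $\rk r=o(1)$. For $x\geq0$, we write $[x]_L$ for the operator $\min(x,L)$.

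\begin{lemma}[Small operators]\label{le:small}
\begin{enumerate}[(i)]
\item If $\sz(x)=o(1)$, then $x\approx0$.
\item If $x\approx0$ and $\|x\|=O(1)$, then $\|x\|_2=o(1)$.
\item If $x\approx x'$ are both invertible and $\|x'^{-1}\|=O(1)$, then $x^{-1}\approx x'^{-1}$.
\item If $x\approx x'$ are both non-negative, then $\tau([x]_L)=\tau([x']_L)+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), let $x=u+r$ with $\|u\|_1+\rk r\leq\beta^2$. Then $u\IND_{|u|\leq\beta}$ has norm at most $\beta$, and $u\IND_{|u|>\beta}$ has rank at most $\beta$.

For (ii), let $x=u+r$ and let $Q$ be the projection onto $(\ker r)^\perp$. Then $x=xQ+u(1-Q)$, so $\|x\|_2\leq\|x\|\sqrt{\rk r}+\|u\|$.

For (iii), let $x=x'+u+r$ and $x_0=x'+u$. The Neumann series gives $\|x_0^{-1}-x'^{-1}\|=o(1)$, and $x_0^{-1}-x^{-1}=x^{-1}rx_0^{-1}$ has rank at most $\rk r$.

For (iv), replace $u$ and $r$ by their self-adjoint parts, and integrate \eqref{eq:minmax} over $s\in[0,L]$. Then exchange $x$ and $x'$.
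\end{proof}

\subsection{Averaging over the branches}

\begin{lemma}[Averaging]\label{le:average}
Let $x_a\in\cM_a$ with $\|x_a\|\leq C$ for $a\in\cA$. Set $\bar x=k^{-1}\sum_ax_a$ and $X=d^{-1}\sum_aP_ax_aP_a$. Then
\begin{equation}\label{eq:mean}
\dE X=(1-p)\tau(\bar x)+p\,\dE\bar x,\qquad \big\|\dE X-\kappa\tau(\bar x)-(1-\kappa)\dE\bar x\big\|\leq\frac{8C}{\sqrt d},
\end{equation}
and $\|X-\dE X\|_2\leq C/\sqrt d$. If the $x_a$ are self-adjoint, then also $\|X-\dE X\|_4^4\leq48C^4k^2/d^4$.
\end{lemma}

\begin{proof}
An off-diagonal entry of $x_a$ survives in $P_ax_aP_a$ with probability $p^2$, and a diagonal entry with probability $p$. The diagonal entries of $\dE x_a$ all equal $\tau(x_a)$. This gives the formula for $\dE X$. It also gives the second part of \eqref{eq:mean} when $\kappa=1-p$.

Suppose now that the fibration is free. We must bound $(p/k)\sum_au_a$, where $u_a=\dE x_a-\tau(x_a)$. Let $\cA'\subset\cA$ be such that the $\Lambda_a$, $a\in\cA'$, generate their free product $\Lambda'$. The $u_a$ with $a\in\cA'$ preserve the cosets $\lambda\Lambda'$ and act in the same way on each of them. So we may work on $\ell^2(\Lambda')$. Let $\Pi_a$ be the projection onto the reduced words whose last letter lies in $\Lambda_a$. Since $u_a\delta_\lambda$ is supported on $\lambda(\Lambda_a\setminus\{e\})$, we have
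$$
u_a=\Pi_au_a+(1-\Pi_a)u_a\Pi_a .
$$
The $\Pi_a$ are mutually orthogonal, whence $\|\sum_{a\in\cA'}u_a\|\leq2\sqrt k\max_a\|u_a\|\leq4C\sqrt k$. Two disjoint sets of this kind cover $\cA$, and \eqref{eq:mean} follows.

Finally, the operators $Z_a=P_ax_aP_a-\dE[P_ax_aP_a]$ are independent and centered. They satisfy $\|Z_a\|\leq2C$ and $\|Z_a\|_2^2\leq C^2p$. Therefore $\|\sum_aZ_a\|_2^2\leq kpC^2=dC^2$. In the expansion of $\tau((\sum_aZ_a)^4)$, a term vanishes if some index occurs exactly once. At most $3k^2$ terms remain, each bounded by $(2C)^4$.
\end{proof}

\subsection{Contraction and non-alignment}

The map $\Psi(x)=k^{-1}\sum_a\alpha_a(\dE x)$ preserves positivity, and it is a contraction for $\|\cdot\|$ and for $\|\cdot\|_2$. For $\Im w>0$ and $x\in\cM$ with $\Im x\geq0$, set
$$
\Phi_w(x)=\big(B-w-(1-\kappa)\Psi(x)\big)^{-1}.
$$
Then $\Im\Phi_w(x)\geq0$ and $\|\Phi_w(x)\|\leq1/\Im w$. By the resolvent identity, $\Phi_w$ is Lipschitz with constant $(\Im w)^{-2}$ for both norms. The next lemma reduces an approximate fixed point equation in $\cM$ to a scalar one.

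\begin{lemma}[Contraction]\label{le:contract}
There is a probability measure $\nu$ on $\dR$, not depending on $w$ or $z$, whose Stieltjes transform $g_\nu(w)=\int(s-w)^{-1}\mathrm d\nu(s)$ has the following property. If $\Im w\geq1/L$, $\Im x\geq0$ and $\|x-\Phi_w(x)\|_2=o(1)$, then $\tau(x)=g_\nu(w)+o(1)$.
\end{lemma}

\begin{proof}
Fix $x,x'$ with non-negative imaginary parts, and let $n\geq1$. The function $w\mapsto\Phi_w^n(x)-\Phi_w^n(x')$ is analytic. Its norm is at most $2/\Im w$ everywhere, and at most $4^{1-n}$ when $\Im w\geq2$. For $0<\sigma\leq1$, the three lines theorem on the strip $\sigma/2\leq\Im w\leq2$ gives
\begin{equation}\label{eq:threelines}
\|\Phi_w^n(x)-\Phi_w^n(x')\|\leq\frac4\sigma\,4^{(1-n)\sigma/4}\qquad\text{for }\Im w\geq\sigma .
\end{equation}
This bound is uniform in $x$ and $x'$. So $\Phi_w^n(x)$ converges, locally uniformly in $w$, to a fixed point $R_w$ which does not depend on $x$. The function $w\mapsto\tau(R_w)$ is analytic and has non-negative imaginary part. Since $B$ is bounded, $is\,\tau(R_{is})\to-1$ as $s\to\infty$. Hence $\tau(R_w)=g_\nu(w)$ for a probability measure $\nu$.

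If $\Im w\geq1/L$, the Lipschitz bound gives $\|x-\Phi_w^n(x)\|_2\leq nL^{2n}\|x-\Phi_w(x)\|_2$. We combine this with \eqref{eq:threelines} for $x'=R_w$ and $\sigma=1/L$, and let $n$ tend to infinity slowly enough.
\end{proof}

\begin{lemma}[Non-alignment]\label{le:align}
For $j=0,1$, assume that $\Im z_j>0$, $\Im t_j\geq\veps/2$ and $t_j=g_\nu(z_j+\kappa t_j)+o(1)$. Then
$$
|t_1-t_0|\leq\frac{5|z_1-z_0|}{\kappa_0^2\veps^2}+o(1).
$$
\end{lemma}

\begin{proof}
Set $w_j=z_j+\kappa t_j$ and $u_j(s)=(s-w_j)^{-1}$. Subtracting the two equations gives
$$
(w_1-w_0)\Big(1-\kappa\int u_0u_1\,\mathrm d\nu\Big)=z_1-z_0+o(1).
$$
We have $\kappa\int|u_j|^2\mathrm d\nu=\kappa\Im g_\nu(w_j)/\Im w_j\leq1+o(1)$, because $\Im w_j\geq\kappa\Im t_j$. Moreover, $u_0$ and $\bar u_1$ lie in opposite half-planes. By Jensen's inequality,
$$
\int|u_0-\bar u_1|^2\mathrm d\nu\geq\big(\Im g_\nu(w_0)+\Im g_\nu(w_1)\big)^2\geq\veps^2-o(1).
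$$
Since $2\Re(u_0u_1)=|u_0|^2+|u_1|^2-|u_0-\bar u_1|^2$, we deduce that
$$
\Re\Big(1-\kappa\int u_0u_1\,\mathrm d\nu\Big)\geq\frac{\kappa\veps^2}2-o(1)\geq\frac{\kappa\veps^2}4 .
$$
The claim follows from $\kappa|t_1-t_0|\leq|w_1-w_0|+|z_1-z_0|$.
\end{proof}

\subsection{End of the proof}

The quantity that we follow as $\eta$ decreases is
$$
y(z)=\frac1k\sum_a\tau([\Im G^a]_L)=\frac1k\sum_a\tau([\Im G_a]_L).
$$
It is continuous in $z$, by \eqref{eq:minmax} and the norm continuity of the resolvent.

Let $(\widehat G^a)_{a\in\cA}$ be a family in $\cM$. Set $\widehat G_a=\alpha_a(\widehat G^{a^{-1}})$ and $t=k^{-1}\sum_a\tau(\widehat G^a)$. We call the family a \emph{truncation at $z$} if
\begin{enumerate}[(T1)]
\item $\widehat G_a\in\cM_a$, $\|\widehat G_a\|=O(1)$, $\Im\widehat G_a\geq0$ and $\Im t\geq\veps/2$;
\item $\rk(G_a-\widehat G_a)=o(1)$;
\item $\sz\big(d^{-1}P_a(G_a-\widehat G_a)P_a\big)=o(1/k)$.
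\end{enumerate}

\begin{proposition}[Resonances are negligible]\label{prop:trunc}
If $y(z)\geq\veps$, there is a truncation at $z$.
\end{proposition}

We admit this proposition for now and prove Theorem \ref{th:main}.

\medskip
\noindent{\em Step 1: self-consistent equation.} We claim that any truncation at $z$ satisfies
\begin{equation}\label{eq:sc}
t=g_\nu(z+\kappa t)+o(1),\qquad y(z)=\Im t+o(1),\qquad\tau([\Im G]_L)=\Im t+o(1).
\end{equation}
Set $\bar x=k^{-1}\sum_a\widehat G_a$, so that $\tau(\bar x)=t$, and define
$$
\Sigma=\kappa t+(1-\kappa)\dE\bar x,\qquad R=(B-z-\Sigma)^{-1}.
$$
By (T1), $\Im\Sigma\geq\kappa_0\veps/2=1/L$. Hence $\|R\|\leq L$ and $0\leq\Im R\leq L$.

Summing (T3) over $a$ and applying Lemma \ref{le:average} to the $\widehat G_a$, we get $\sz(S-\Sigma)=o(1)$. By (T1) and (T3), we also have $\sz(S-S^a)=o(1)$. Then \eqref{eq:rec} and Lemma \ref{le:small}(i) and (iii) give
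$$
G\approx R,\qquad G^a\approx R .
$$
By (T2) and Lemma \ref{le:small}(ii), it follows that $\|\widehat G^a-R\|_2=o(1)$. Consequently,
$$
t=\tau(R)+o(1),\qquad\|\dE\bar x-\Psi(R)\|_2=o(1).
$$
The last two relations in \eqref{eq:sc} now follow from Lemma \ref{le:small}(iv). For the first one, let $w=z+\kappa t$, so that $\Im w\geq1/L$. We have
$$
R-\Phi_w(R)=(1-\kappa)\,R\,\big(\dE\bar x-\Psi(R)\big)\,\Phi_w(R).
$$
The $\|\cdot\|_2$-norm of the right-hand side is $o(1)$, and Lemma \ref{le:contract} applies.

\medskip
\noindent{\em Step 2: initial scale.} Fix $E$ and let $z_0=E+i\eta_0$. We may assume that $\Im\bar g(z_0)\geq3\veps$, since otherwise there is nothing to prove. At $z_0$, all resolvents have norm at most $1/\eta_0=O(1)$. The resolvent identity gives $\|G-G^a\|\leq1/(d\eta_0^3)$. Hence the $G^a$ themselves form a truncation at $z_0$, whose parameter is $t_0=\bar g(z_0)+o(1)$. By \eqref{eq:sc}, $t_0=g_\nu(z_0+\kappa t_0)+o(1)$ and $y(z_0)\geq2\veps$.

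\medskip
\noindent{\em Step 3: continuity.} Let $z=E+i\eta$ with $0<\eta\leq\eta_0$, and assume that $y(z)\geq\veps$. Proposition \ref{prop:trunc} provides a truncation at $z$, with parameter $t$. By Step 1, Lemma \ref{le:align} and the choice of $\eta_0$, we have $|t-t_0|\leq\veps/2+o(1)$. Using \eqref{eq:sc} again, we find for large $d$ that
\begin{equation}\label{eq:boot}
\min\big(y(z),\tau([\Im G]_L)\big)\geq\Im\bar g(z_0)-\veps\geq2\veps .
\end{equation}
So the continuous function $\eta\mapsto y(E+i\eta)$ takes no value in $[\veps,2\veps)$ on $(0,\eta_0]$. It is at least $2\veps$ at $\eta_0$, and therefore \eqref{eq:boot} holds on the whole interval. Finally, $[\Im G]_L(e,e)\leq\min(\Im g(z),L)$, and the theorem follows. \qed

\section{Resonances}\label{sec:res}

In this section we prove Proposition \ref{prop:trunc}. We assume that $y(z)\geq\veps$, and we fix $a\in\cA$. The index $c$ runs over $\cA\setminus\{a\}$.

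\subsection{Construction of the truncation}

Set $Y_c=[\Im G_c]_L$ and
$$
K=\eta+\frac1d\sum_cP_cY_cP_c,\qquad\bar y=\eta+\frac1k\sum_c\tau(Y_c).
$$
We have $\bar y\geq\veps-L/k\geq3/(2L)$. We apply Lemma \ref{le:average} to the $Y_c$, with $x_a=0$. It gives $\dE K\geq\kappa_0(\veps-L/k)-o(1)\geq3/(2L)$. Let
$$
Q=\IND_{K<1/L}.
$$
By \eqref{eq:minmax}, $\tau(Q)\leq\tau(\IND_{|K-\dE K|>1/(2L)})$. Markov's inequality and the two moment bounds of Lemma \ref{le:average} then give
\begin{equation}\label{eq:tauQ}
\tau(Q)=O(1/d)\qquad\text{and}\qquad\tau(Q)=O(k^2/d^4).
\end{equation}

Since $K\leq\eta+\Im S^a$, the operator $K^{-1/2}(B-z-S^a)K^{-1/2}$ has imaginary part at most $-1$. Its inverse $U$ thus satisfies
\begin{equation}\label{eq:dom}
G^a=K^{-1/2}UK^{-1/2},\qquad\|U\|\leq1 .
\end{equation}
We define
$$
\widehat G^a=(1-Q)G^a(1-Q).
$$
Then $\|\widehat G^a\|\leq L$, $\Im\widehat G^a\geq0$ and $\rk(G^a-\widehat G^a)\leq2\tau(Q)=o(1)$. Moreover,
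$$
\Im\tau(\widehat G^a)\geq\tau\big((1-Q)[\Im G^a]_L(1-Q)\big)\geq\tau([\Im G^a]_L)-L\tau(Q),
$$
so that $\Im t\geq y(z)-o(1)\geq\veps/2$. The automorphism $\alpha_{a^{-1}}$ maps $G^a$, the $P_c$ and the $G_c$ into $\cM_{a^{-1}}$. So it also maps $\widehat G^a$ into $\cM_{a^{-1}}$. This proves (T1) and (T2).

By \eqref{eq:stat}, property (T3) amounts to
\begin{equation}\label{eq:goal}
\sz\big(d^{-1}P_a(G^a-\widehat G^a)P_a\big)=o(1/k).
\end{equation}
Note that $P_a$ is independent of the pair $(G^a,K)$.

\subsection{The case $p\geq d^{-1/4}$}

Here it is enough to count dimensions. By \eqref{eq:tauQ},
$$
k\rk(G^a-\widehat G^a)=O(k^3/d^4)=O\big(1/(p^3d)\big)=O(d^{-1/4}),
$$
which implies \eqref{eq:goal}.

\subsection{The case $p<d^{-1/4}$}

Now $\tau(Q)$ may be much larger than $1/k$, and we must gain a factor $p$ from the projection $P_a$. For this we control the diagonal entries of $K^{-1}$.

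\begin{lemma}[Diagonal bound]\label{le:diag}
Let $y_*=\bar y-2Lp-d^{-1/4}$. If $p<d^{-1/4}$, then
$$
\dP\big(K^{-1}(e,e)>1/y_*\big)\leq\exp\big(-\sqrt d/(2L^2)\big).
$$
\end{lemma}

\begin{proof}
Let $V_c$ be the closed span of the vectors $Y_c^{1/2}\delta_\lambda$ with $\lambda\neq e$ and $P_c(\lambda,\lambda)=1$. Let $\xi_c\in[0,L]$ be the squared distance from $Y_c^{1/2}\delta_e$ to $V_c$. If $\psi(e)=1$ and $P_c(e,e)=1$, then $Y_c^{1/2}P_c\psi\in Y_c^{1/2}\delta_e+V_c$. Therefore
\begin{equation}\label{eq:parallel}
\frac1{K^{-1}(e,e)}=\inf_{\psi(e)=1}\langle\psi,K\psi\rangle\geq\eta+\frac1d\sum_cP_c(e,e)\,\xi_c .
\end{equation}

We next bound $\dE\xi_c$ from below. Let $\Pi\in\cM$ be the projection onto the closed range of $Y_c^{1/2}P_c$. Then $\tau(\Pi)\leq\tau(P_c)=p$. On the event $\{P_c(e,e)=0\}$, the range of $\Pi$ is $V_c$, so that $Y_c(e,e)-\xi_c=\|\Pi Y_c^{1/2}\delta_e\|^2$. This event is independent of $(Y_c,\xi_c)$. Hence
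$$
(1-p)\big(\tau(Y_c)-\dE\xi_c\big)\leq\tau\big(Y_c^{1/2}\Pi Y_c^{1/2}\big)\leq Lp ,
$$
and $\dE\xi_c\geq\tau(Y_c)-2Lp$.

The right-hand side of \eqref{eq:parallel} thus has mean at least $\bar y-2Lp$. The variables $W_c=P_c(e,e)\xi_c$ are independent and non-negative, with $\sum_c\dE W_c^2\leq dL^2$. Chernoff's bound, with $\exp(-s)\leq1-s+s^2/2$ for $s\geq0$, gives
$$
\dP\Big(\sum_c(W_c-\dE W_c)\leq-s\Big)\leq\exp\big(-s^2/(2dL^2)\big).
$$
We take $s=d^{3/4}$.
\end{proof}

Let $D\in\cM$ be the diagonal projection onto $\{\lambda:K^{-1}(\lambda,\lambda)\leq1/y_*\}$. By Lemma \ref{le:diag}, $\tau(1-D)=o(1/d)$. We also have $1/y_*=1/\bar y+o(1)=O(1)$. We claim that
\begin{equation}\label{eq:DQK}
\tau(DQK^{-1})=o(1).
\end{equation}
Indeed, let $h(s)=s^{-1}\IND_{s\geq1/L}$, so that $QK^{-1}=K^{-1}-h(K)$. Since $\bar y\geq3/(2L)$, we have $|h(s)-1/\bar y|\leq2L^2|s-\bar y|$ for $s>0$. By Lemma \ref{le:average}, $\|K-\bar y\|_2\leq L/\sqrt d+pL=o(1)$. Therefore
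$$
\tau(DQK^{-1})\leq\dE\big|1/y_*-h(K)(e,e)\big|\leq|1/y_*-1/\bar y|+\|h(K)-1/\bar y\|_2=o(1).
$$

Now set $P=P_aD$. Replacing $P_a$ by $P$ in \eqref{eq:goal} changes the operator by a term of rank at most
$$
2\tau(P_a-P)=2p\,\tau(1-D)=o(1/k).
$$
By independence and \eqref{eq:DQK},
$$
\|PQK^{-1/2}\|_2^2=p\,\tau(DQK^{-1})=o(p),\qquad\|P(1-Q)K^{-1/2}\|_2^2\leq\|PK^{-1/2}\|_2^2\leq p/y_* .
$$
We write $G^a-\widehat G^a=QG^a+(1-Q)G^aQ$ and insert \eqref{eq:dom}. H\"older's inequality gives
$$
\|P(G^a-\widehat G^a)P\|_1\leq2\,\|PQK^{-1/2}\|_2\,\|PK^{-1/2}\|_2=o(p).
$$
Since $p/d=1/k$, this proves \eqref{eq:goal} and Proposition \ref{prop:trunc}. \qed

\section{From resolvent to spectral measures}\label{sec:spec}

\subsection{Proof of Corollary \ref{cor:main}}

For a vertex $x$, set
$$
f_x(E)=\frac1\pi\limsup_{\eta\downarrow0}\Im\langle\delta_x,(H-E-i\eta)^{-1}\delta_x\rangle .
$$
For almost every $E$, this is a finite limit and equals the density of the absolutely continuous part of the spectral measure of $H$ at $\delta_x$. By Theorem \ref{th:main}, Fubini's theorem and bounded convergence,
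\begin{equation}\label{eq:density}
\pi\,\dE f_e(E)\geq\Im\bar g(E+i\eta_0)-3\veps\qquad\text{for almost every }E .
\end{equation}

For a fixed $E$, call a cluster \emph{good} if it contains a vertex $x$ with $0<f_x(E)<\infty$. This property is measurable and invariant under $\Gamma$, and no finite cluster has it. By \eqref{eq:density}, for almost every $E\in I$, a good cluster exists with positive probability. By ergodicity, one exists almost surely.

We now use the theorem of Lyons and Schramm \cite{LS}: for Bernoulli percolation on a Cayley graph and any invariant measurable property, almost surely either all infinite clusters have the property or none does. So all infinite clusters are good. By Fubini's theorem, almost surely this holds for almost every $E\in I$. This proves (i).

For (ii), we apply \eqref{eq:density} with a parameter $\veps'$ in place of $\veps$. The function $\pi^{-1}\Im\bar g(\cdot+i\eta_0)$ is the density of the convolution of the mean spectral measure of $H$ with a Cauchy law of scale $\eta_0\leq1$. The mean spectral measure has second moment $p(k+|\cB|)/d\leq1+M$. Hence there is $J=J(M,\veps)$ such that this convolution gives mass at least $1-\veps/2$ to $[-J,J]$. With $\veps'=\min(1,\veps/(4J))$, we get
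$$
\dE\mu_e^{\ac}(\dR)\geq\int_{-J}^J\dE f_e(E)\,\mathrm dE\geq1-\frac\veps2-\frac{6J\veps'}\pi\geq1-\veps .
$$
The same computation shows that the set $I$ associated with $\veps'$ is not empty, so (i) completes the proof. \qed

\subsection{Proof of Theorem \ref{th:coxeter}}

\noindent{\em Step 1: the fibration.} Consider the graph on the generators in which linked generators are adjacent. Let $\cA$ be a maximal set of generators at mutual distance at least $4$ in this graph, and let $\cB$ be its complement. By maximality, $q\leq Mk$ with $M=1+\Delta+\Delta^2+\Delta^3$. No two elements of $\cA$ are linked, and all finite exponents are even. So sending $\cB$ to $e$ defines a homomorphism onto the free product of the groups $\langle a\rangle$, $a\in\cA$. The Cayley graph therefore fibres over a tree of degree $k$.

\medskip
\noindent{\em Step 2: freeness.} The description of $\Lambda$ that follows is a special case of \cite{BD}. By the Reidemeister--Schreier method, $\Lambda$ is presented by the generators $b_v=vbv^{-1}$, for $b\in\cB$ and $v\in F$, and the relations
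$$
b_v^2=e,\qquad(b_vb'_v)^{n_{bb'}}=e,\qquad(b_vb_{va})^{n_{ab}/2}=e\quad(a\in\cA).
$$
When $n_{ab}=2$, the last relation identifies $b_v$ with $b_{va}$. Each $b$ is linked to at most one $a\in\cA$. So, after these identifications, each pair of distinct generators is subject to at most one relation, and we have a Coxeter presentation of $\Lambda$.

Let $J_a=\{b_v:b\in\cB,\,v\in T_a\}$, and let $a\neq a'$. The subtrees $T_a$ and $T_{a'}$ are at distance $2$, and $e$ is the only vertex within distance $1$ of both. Hence $J_a$ and $J_{a'}$ are disjoint. A relation between an element of $J_a$ and an element of $J_{a'}$ would have to be of the second type with $v=e$. It would require links between $a$ and $b$, between $b$ and $b'$, and between $b'$ and $a'$. Our choice of $\cA$ excludes this.

A subset of the generators of a Coxeter group generates the Coxeter group with the induced presentation \cite[Ch.~IV, \S1.8]{Bou}. So the groups $\Lambda_a=\langle J_a\rangle$ generate their free product, and the fibration is free. Since $d\geq pq/M$, Corollary \ref{cor:main}(ii) with $\kappa_0=1$ gives the first claim.

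\medskip
\noindent{\em Step 3: the interval.} We check that the mean spectral measure of $A/\sqrt{pq}$ tends to the semicircle law on $[-2,2]$ as $pq\to\infty$, with $\Delta$ fixed. The quantity $\dE A^j(e,e)$ is a sum over the words of length $j$ equal to $e$. Each word has weight $p^\ell$, where $\ell$ is the number of distinct edges crossed by the corresponding walk. Since the group is even, each letter occurs an even number of times in such a word. A word with $r$ distinct letters has $\ell\geq r$. So the words with $r<j/2$ contribute $o((pq)^{j/2})$. The same is true of the words with $r=j/2$ which contain two linked letters, since there are $O(q^{r-1})$ of them.

The letters of any other word generate a free product. The word is then equal to $e$ if and only if its equal letters form a non-crossing pairing, and in that case $\ell=j/2$. The moments thus converge to those of the semicircle law.

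Let $\rho=q/k\in[1,M]$. It follows that, on compact subsets of the upper half-plane, $\bar g$ is within $o(1)$ of the Stieltjes transform of the semicircle law of variance $\rho$. On the set $\{|\Re z|\leq E\sqrt\rho,\ 0<\Im z\leq1\}$, the imaginary part of this transform is at least some $\beta=\beta(E,M)\in(0,1]$. Apply Corollary \ref{cor:main}(i) with $\beta/4$ in place of $\veps$. For large $pq$, the set $I$ contains $[-E\sqrt\rho,E\sqrt\rho]$. It remains to multiply by $\sqrt d$. \qed

\subsection{Proof of Theorem \ref{th:tiling}}

The lattice $X_{4,q}$ is the Cayley graph of the reflection group of a right-angled regular $q$-gon. This is an even Coxeter group with $\Delta=2$, so Theorem \ref{th:coxeter} applies. Assume from now on that $m\geq5$. Since $q\geq pq$, we may assume that $q\geq2m^2$. Write $q=2mr+j$ with $0\leq j<2m\leq2r$.

\medskip
\noindent{\em Step 1: a group acting on the tiling.} Take $r$ regular hyperbolic $m$-gons with angles $2\pi/q$, and glue them along sides into a chain. Glue one more such polygon, called an \emph{ear}, to each of them. We obtain a topological disc with all its vertices on the boundary. We close it up as follows.
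\begin{itemize}
\item On the $i$-th ear, identify four consecutive boundary sides according to the word $a_ib_ia_i^{-1}b_i^{-1}$.
\item Choose $j$ of the boundary sides of the chain, of which there are at least $2r$. To each, glue the one-sided cone obtained as the quotient of the $m$-gon by its rotation group.
\item Fold every remaining boundary side at its midpoint.
\end{itemize}
Each operation identifies all the endpoints of the sides involved. The result is therefore a closed oriented surface with a single vertex. There are $2mr+j=q$ corners at this vertex, so its total angle is $2\pi$. The only singularities are cone points of angle $\pi$ or $2\pi/m$.

By Poincar\'e's polygon theorem \cite{Maskit}, this surface is the quotient of the hyperbolic plane by a discrete group $\Gamma$, and its cells lift to the regular tiling. The group $\Gamma$ acts simply transitively on the vertices. So $X_{m,q}$ is its Cayley graph, with the edges of the surface as generators. The relations are the boundary words of the $2r$ polygons, the $m$-th powers of the edges bounding a cone, and the squares of the folded edges.

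The letters $a_i$ and $b_i$ occur only in the relation of the $i$-th ear. This relation reads $a_ib_ia_i^{-1}=w_ib_i$, where the word $w_i$ contains none of the letters $a_l,b_l$. Let $\cA=\{a_1^{\pm1},\ldots,a_r^{\pm1}\}$, and let $\cB$ consist of the other generators. Sending $\cB$ to $e$ maps $\Gamma$ onto the free group on the $a_i$. The graph thus fibres over a tree of degree $k=2r$, and $q\leq(m+1)k$.

\medskip
\noindent{\em Step 2: freeness.} Let $\Gamma_1$ be the group presented by all generators other than the $a_i$ and $b_i$, and all relations other than those of the ears. Let $\Gamma_0$ be the free product of $\Gamma_1$ with the free group on $b_1,\ldots,b_r$. The $b_i$ form a free family in $\Gamma_0$. So do the $w_ib_i$, because $b_i\mapsto w_ib_i$ extends to an automorphism of $\Gamma_0$ fixing $\Gamma_1$. The group $\Gamma$ is the HNN extension of $\Gamma_0$ by the relations $a_ib_ia_i^{-1}=w_ib_i$.

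Hence $\Lambda$ is the amalgam, along the Cayley tree of $F$, of the vertex groups $v\Gamma_0v^{-1}$ over infinite cyclic edge groups. The amalgam $\Lambda(T)$ along a subtree $T$ embeds in $\Lambda$ \cite[Ch.~I]{Serre}, and $\Lambda_a\subset\Lambda(T_a)$. For $T=\{e\}\cup T_{a_1}\cup\dots\cup T_{a_r}$, we have
$$
\Lambda(T)=\Gamma_0*_C\big(\Lambda(T_{a_1})*\dots*\Lambda(T_{a_r})\big).
$$
Here $C$ is free of rank $r$, and its $i$-th generator is sent to $w_ib_i\in\Gamma_0$ and to $a_ib_ia_i^{-1}\in\Lambda(T_{a_i})$. Both maps are injective on $C$, so the second factor embeds in $\Lambda(T)$. Thus the $\Lambda_{a_i}$ generate their free product. The same argument, with $b_i$ in place of $w_ib_i$, applies to the $\Lambda_{a_i^{-1}}$.

The fibration is therefore free. As $d\geq pq/(m+1)$, Corollary \ref{cor:main}(ii) with $\kappa_0=1$ completes the proof. \qed

\subsection{Proof of Theorem \ref{th:product}}

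For (i), let $F$ be the free product of $k$ groups of order two, and let $\Lambda$ be the group of the given Cayley graph. The product graph is a Cayley graph of $F\times\Lambda$. The projection onto $F$ is a fibration with $|\cB|\leq Mk$, and Corollary \ref{cor:main}(ii) applies.

For (ii), choose a finite index subgroup which maps onto the free group of rank two, and suppose that it has $r$ generators. Let $\Gamma$ be the preimage of a subgroup of index $n$ of that free group. By Schreier's formula, $\Gamma$ has a generating set of size at most $nr$ and maps onto a free group of rank $n+1$. Let $\cA$ consist of lifts of a basis of this free group and their inverses, so that $k=2(n+1)$. Multiply each generator of $\Gamma$ by a word in $\cA$ to bring it into the kernel. Let $\cB$ consist of the resulting non-trivial elements and their inverses.

This gives a fibration with $|\cB|\leq rk$. We conclude by Corollary \ref{cor:main}(ii), with $M=r$, $\kappa_0=1/2$ and $n$ large. \qed

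\end{document}
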